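\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\wt}{\widetilde}
\newcommand{\R}{{\cal R}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cS}{{\cal S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\title{Time-Independent Gravitational Fields\\ with Prescribed Multipole Moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This article deals with the gravitational field far from an isolated, time-independent source. In Newton's theory such a field amounts to a sequence of multipole moments for which the multipole series converges at large distances. We show that the same holds in Einstein's theory, with the same condition on the moments. No spatial symmetry is assumed and the mass is arbitrary.

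Relativistic moments were defined by Geroch \cite{Ge} for static and by Hansen \cite{Ha} for stationary fields. Beig and Simon \cite{BeSi} and Kundu \cite{Ku} proved that a stationary vacuum field of non-zero mass is conformally analytic at spatial infinity and is determined by its moments. In their review, Beig and Schmidt \cite{BS} single out the converse as the main open problem about far fields: for which sequences of moments does the expansion converge? For static fields the question goes back to a conjecture in \cite{Ge}.

Several partial answers have been given since. B\"ackdahl and Herberthson \cite{BH} showed that the Newtonian growth condition is necessary, taking analyticity at infinity as a hypothesis when the mass vanishes, and they conjectured that it is sufficient. Sufficiency was proved by B\"ackdahl \cite{Ba} under axial symmetry and by Herberthson \cite{He} for static fields of any mass. Friedrich \cite{Fr} and Ace\~na \cite{Ac} characterized the static and the stationary solutions of non-zero mass by growth conditions on ``null data''. These differ from the moments and are related to them by an implicit nonlinear map. Herberthson's proof controls this map in the static case.

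Our results are the following. To our knowledge they are new beyond the cases just listed.
\begin{enumerate}
\item[(i)] Any mass and angular momentum moments whose Newtonian series converges near infinity belong to a stationary vacuum solution. It defines an asymptotically flat spacetime exactly when the angular momentum monopole vanishes.
\item[(ii)] The region of convergence is estimated in terms of the moments. In the weak-field limit the estimate is sharp and gives the Newtonian region.
\item[(iii)] Every asymptotically flat stationary vacuum solution is conformally analytic at infinity and is determined by its moments, also when the mass is zero.
\item[(iv)] All of this extends to the Einstein--Maxwell equations, and more generally to three-dimensional gravity coupled to a harmonic map into a symmetric space of any signature.
\end{enumerate}

The paper is arranged as follows. Sects.~2.1 and 2.2 contain the field equations and the definition of the moments. In Sect.~2.3 we choose a gauge in which the field equations reduce to a radial equation for the metric and a Laplace-type equation for the potentials. In Sect.~3.1 we introduce norms on power series for which inverting the Laplacian, with the moments held fixed, gains two full derivatives. Existence then follows in Sect.~3.2 from the contraction principle, without use of null data. In Chapter~4 we start instead from an arbitrary solution. Sect.~4.1 provides a compactification of finite differentiability. In Sect.~4.2 we derive conformal field equations which stay regular at zero mass, and conclude that the solution is one of those already constructed. Sect.~4.3 collects the results in the main theorem.

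Everything below concerns a neighbourhood of infinity. We do not discuss which far fields can be joined to a reasonable matter source.

\section{Field Equations}
\subsection{Generalities}

We write a stationary spacetime metric as
\begin{equation}\label{g}
g_{\mu\nu}dx^\mu dx^\nu=V(dt+\varphi_i dx^i)^2-V^{-1}h_{ij}dx^idx^j,\qquad V<0 .
\end{equation}
The fields $V,\varphi_i,h_{ij}$ live on the quotient space $N$, which for us is the exterior of a ball in ${\bf R}^3$. (Our $h_{ij}$ is the $\bar h_{ij}$ of \cite{BS}.) In vacuum there is a twist potential $\omega$ with
\begin{equation}\label{twist}
d\varphi=V^{-2}*d\omega ,
\end{equation}
where $*$ refers to $h_{ij}$. Hansen's potentials are
\begin{equation}\label{hansen}
\phi_M=\frac{1-V^2-\omega^2}{4V},\qquad \phi_S=-\frac{\omega}{2V}.
\end{equation}
Let $D_i$ and $\R_{ij}$ be the connection and the Ricci tensor of $h_{ij}$. The vacuum equations for $\phi=(\phi_M,\phi_S)$ are (see \cite{BS}, Sect.~2.3)
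\begin{align}
\R_{ij}&=q_{AB}(\phi)\,D_i\phi^A D_j\phi^B, \label{ric}\\
D^2\phi^A&=-\Gamma^A_{BC}(\phi)\,D^i\phi^B D_i\phi^C, \label{harm}
\end{align}
where $\Gamma^A_{BC}$ are the Christoffel symbols of the hyperbolic metric
\begin{equation}
q=2\,dz\cdot dz-\frac{8\,(z\cdot dz)^2}{1+4\,z\cdot z},\qquad z\in{\bf R}^2 .
\end{equation}
The stationary Einstein--Maxwell equations have the same form. There $\phi$ consists of two complex Ernst potentials $\xi,\eta$, and
\begin{equation}
q=2\,\frac{|d\xi|^2-|d\eta|^2+|\xi\, d\eta-\eta\, d\xi|^2}{(1-|\xi|^2+|\eta|^2)^2}
\end{equation}
(see \cite{HP}; multipole expansions for this system were studied by Simon \cite{Si}).

From now on $q$ is any real-analytic non-degenerate metric near $0\in{\bf R}^d$ such that
\begin{equation}\label{even}
q_{AB}(-z)=q_{AB}(z).
\end{equation}
Thus $\Gamma^A_{BC}$ is odd. Besides the two examples, this covers every symmetric space in normal coordinates, and so the Kaluza--Klein and supergravity models of \cite{BMG}.

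\subsection{Boundary Conditions, Multipole Moments}

By a \emph{solution} we mean a smooth pair $(h,\phi)$ satisfying (\ref{ric}) and (\ref{harm}) for large $r=|x|$. It is \emph{asymptotically flat} if, for some $\alpha>0$,
\begin{equation}\label{af}
h_{ij}-\delta_{ij}=O(r^{-\alpha}),\qquad \phi=O(r^{-\alpha}),
\end{equation}
and the first and second derivatives are $O(r^{-\alpha-1})$ and $O(r^{-\alpha-2})$. Two solutions are \emph{equivalent} if a diffeomorphism between neighbourhoods of infinity takes one into the other.

A $C^m$ \emph{compactification} consists of a chart on $\wt N=N\cup\{\Lambda\}$ around the point at infinity $\Lambda$ and a function $\Omega>0$ on $N$ with the following properties. The fields
\begin{equation}
\Omega,\qquad \wt h_{ij}=\Omega^2h_{ij},\qquad f=\Omega^{-1/2}\phi
\end{equation}
extend to $\Lambda$ in a $C^m$ manner, $\wt h_{ij}$ being Riemannian, and
\begin{equation}\label{Om}
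\Omega=0,\qquad \wt D_i\Omega=0,\qquad \wt D_i\wt D_j\Omega=2\wt h_{ij}\qquad\mbox{at }\Lambda .
\end{equation}
For a smooth compactification one sets \cite{Ge,Ha} $P=f$ and
\begin{equation}\label{rec}
P_{i_1\ldots i_{m+1}}=TS\Big[\wt D_{i_{m+1}}P_{i_1\ldots i_m}-\frac{m(2m-1)}{2}\,\wt\R_{i_1i_2}P_{i_3\ldots i_{m+1}}\Big],
\end{equation}
where $TS$ is the symmetric trace-free part. The moments are the values of these tensors at $\Lambda$. We fix an orthonormal frame at $\Lambda$ and encode them in the ${\bf R}^d$-valued harmonic polynomials
\begin{equation}
H_\ell(y)=\frac1{\ell!}\,P_{i_1\ldots i_\ell}(\Lambda)\,y^{i_1}\cdots y^{i_\ell}.
\end{equation}
We use one known property of (\ref{rec}), which does not depend on the field equations \cite{Ge,Be,vV}: \emph{the moments do not change when $\Omega$ is multiplied by a smooth function with value $1$ and vanishing gradient at $\Lambda$.} (A non-zero gradient corresponds to a shift of the origin.)

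Let $\cH_\ell$ be the space of real homogeneous harmonic polynomials of degree $\ell$ on ${\bf R}^3$, with the norm
\begin{equation}\label{Ynorm}
|Y|^2=\frac{2\ell+1}{4\pi}\int_{S^2}Y^2 .
\end{equation}
Norms of objects with several components are always summed over the components. For an arbitrary sequence $H=(H_\ell)$, $H_\ell\in\cH_\ell\otimes{\bf R}^d$, put
\begin{equation}
R_N(H)=\limsup_{\ell\to\infty}|H_\ell|^{1/\ell}.
\end{equation}
The Newtonian series $\sum_\ell H_\ell(x)\,r^{-2\ell-1}$ converges outside the sphere of radius $R_N$, and outside no smaller sphere. We call $H$ \emph{admissible} if $R_N(H)<\infty$. This is the growth condition of \cite{BH}.

\subsection{Radial Gauge}

Let $y^i=x^i/r^2$, $\rho=|y|=1/r$ and $y_i=y^i$. In this section and in Chapter~3, $\partial_i=\partial/\partial y^i$, $\Delta=\partial_i\partial_i$ and
\[
X=y^i\partial_i=-r\,\partial_r .
\]
We say that a compactification is in \emph{radial gauge} if, in the chart $y^i$,
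\begin{equation}\label{gauge}
\Omega=\rho^2,\qquad \wt h_{ij}=\delta_{ij}+k_{ij},\qquad k_{ij}y^j=0 .
\end{equation}
So the $y^i$ are normal coordinates of $\wt h$, as in \cite{BH,He}, and $\Omega$ is the squared distance from $\Lambda$. A symmetric power series with $k_{ij}y^j=0$ has no terms of degree $0$ or $1$. In polar coordinates $\vartheta^a$,
\begin{equation}
\wt h=d\rho^2+\rho^2\gamma_{ab}\,d\vartheta^a d\vartheta^b,\qquad h=dr^2+r^2\gamma_{ab}\,d\vartheta^a d\vartheta^b ,
\end{equation}
and the components of $h$ in the chart $x^i$ are again $\delta_{ij}+k_{ij}$. We write
\[
K=\tfrac12\gamma^{-1}X\gamma,\qquad \tau=\tr K,\qquad \langle a,b\rangle=q_{AB}(\phi)\,a^Ab^B .
\]
In Cartesian components $K=\frac12\wt h^{-1}Xk$.

The spheres $r=$ const have shape operator $(1-K)/r$ with respect to $h$. In three dimensions the curvature operator $\R^a{}_{rbr}$ equals $G^a{}_b-G^c{}_c\,\delta^a_b$, with $G_{ij}$ the Einstein tensor of $h$. The Riccati equation for the shape operator is therefore the identity
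\begin{equation}\label{riccati}
(XK-K+K^2)^a{}_b=-r^2\,(G^a{}_b-G^c{}_c\,\delta^a_b).
\end{equation}
Equ.~(\ref{ric}) says that $G_{ij}=T_{ij}$, where $T_{ij}=\langle D_i\phi,D_j\phi\rangle-\frac12h_{ij}\langle D^l\phi,D_l\phi\rangle$. For $\phi=\rho f$ we have
\begin{align}
r^2\,(T^a{}_b-T^c{}_c\,\delta^a_b)&=\rho^2\gamma^{ac}\langle\partial_cf,\partial_bf\rangle+\tfrac12\rho^2\mu\,\delta^a_b,\label{T}\\
\mu&:=\langle f+Xf,f+Xf\rangle-\gamma^{ab}\langle\partial_af,\partial_bf\rangle\nonumber\\
&\phantom{:}=\langle f+Xf,f+Xf\rangle+\langle Xf,Xf\rangle-\rho^2\wt h^{ij}\langle\partial_if,\partial_jf\rangle .\nonumber
\end{align}
Insert (\ref{T}) into (\ref{riccati}), use $XK=\frac12\gamma^{-1}X^2\gamma-2K^2$, lower an index with $\gamma$ and return to Cartesian components. The result is
\begin{equation}\label{keq}
X(X-1)k_{ij}=\cF_{ij}:=\tfrac12\wt h^{lm}(Xk_{il})(Xk_{jm})-2\langle v_i,v_j\rangle-\mu\,(\rho^2\wt h_{ij}-y_iy_j),
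\end{equation}
where $v_i=\rho^2\partial_if-y_iXf$. The map $A\mapsto A-(\tr A)1$ on $2\times2$ matrices is injective, so (\ref{keq}) is equivalent to the tangential equations $G_{ab}=T_{ab}$. Its trace is
\begin{equation}\label{trace}
(X-1)\tau+\tr K^2=-\rho^2\langle f+Xf,f+Xf\rangle .
\end{equation}
Next, $r^2D^2=X^2-X+\tau X+\Delta_\gamma$ and $\rho^2\wt D^2=X^2+X+\tau X+\Delta_\gamma$ on scalars. Hence $D^2(\rho f)=\rho^5(\wt D^2f+\rho^{-2}\tau f)$, and (\ref{harm}) is equivalent to
\begin{equation}\label{feq}
\wt D^2f^A+\rho^{-2}\tau f^A+\rho^{-1}\Gamma^A_{BC}(\rho f)\big(f^Bf^C+2f^BXf^C+\rho^2\wt h^{ij}\partial_if^B\partial_jf^C\big)=0 .
\end{equation}
By (\ref{even}), $q_{AB}(\rho f)$ and $\rho^{-1}\Gamma^A_{BC}(\rho f)$ are power series in $\rho^2$ and $f$. The only term in (\ref{keq}) and (\ref{feq}) which might be singular is $\rho^{-2}\tau$.

Every formal power series in $y$ has a unique decomposition
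\begin{equation}\label{dec}
u=\sum_{j,\ell\ge0}\rho^{2j}u_{j\ell},\qquad u_{j\ell}\in\cH_\ell .
\end{equation}
We call $\sum_\ell u_{0\ell}$ its \emph{harmonic part}, and write $u_{[n]}$ for the homogeneous part of $u$ of degree $n$. A polynomial vanishes on the complex null cone $\zeta\cdot\zeta=0$ if and only if it is divisible by $\rho^2$.

\paragraph{Lemma 1:} Let $k$ and $f$ be analytic in a ball around $y=0$ and satisfy (\ref{gauge}) and (\ref{keq}). Then
\begin{enumerate}
\item[(a)] the power series $\tau$ is divisible by $\rho^2$;
\item[(b)] the moments are the harmonic part of $f$, i.e.\ $H_\ell=f_{0\ell}$;
\item[(c)] if (\ref{feq}) holds as well, then $(\rho^{-4}\wt h,\rho f)$ is a solution.
\end{enumerate}

\paragraph{Proof:} (a) Extend the fields holomorphically and restrict them to a line $y=t\zeta$, with $\zeta\ne0$ a complex null vector. From (\ref{gauge}) we have $Ky=0$ and $y^TK=0$. Thus $K$ is triangular with respect to the flag ${\bf C}\zeta\subset\zeta^\perp\subset{\bf C}^3$, and only its middle diagonal entry can be non-zero. It follows that $\tr K^2=\tau^2$ on the line, and (\ref{trace}) becomes $t\dot\tau-\tau+\tau^2=0$. Since $\tau=O(t^2)$, there can be no lowest non-vanishing Taylor coefficient. So $\tau$ vanishes on the null cone.

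(b) The argument is that of \cite{BH}. The Riccati equation for $\wt h$ gives $\wt\R_{ij}y^iy^j=-(X+1)\tau-\tr K^2$, which vanishes on the null cone by the proof of (a). The line $t\zeta$ is an affinely parametrized null geodesic of $\wt h$. Contract (\ref{rec}) with $\zeta$ in all indices. The trace terms and the Ricci term drop out, and the functions $p_m(t)=P_{i_1\ldots i_m}(t\zeta)\zeta^{i_1}\cdots\zeta^{i_m}$ satisfy $p_{m+1}=\dot p_m$. Hence $H_\ell$ and $f_{[\ell]}$ agree on the null cone.

(c) Let $\cE_{ij}=G_{ij}-T_{ij}$. We know that $\cE_{ab}=0$, and (\ref{harm}) together with the Bianchi identity gives $D^i\cE_{ij}=0$. The angular components of this equation read $\partial_r(r^2\sqrt{\det\gamma}\,\cE_{ra})=0$. The Cartesian components of $\cE$ are $O(r^{-4})$, so $r^2\cE_{ra}\to0$ and therefore $\cE_{ra}=0$. The radial component now reads $\partial_r(r^2\sqrt{\det\gamma}\,\cE_{rr})=0$, and $\cE_{rr}=0$ for the same reason.\eop

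\section{Far Fields with Prescribed Moments}
\subsection{Estimates for Power Series}

We first look at the flat problem. By Lemma~1 we have to solve Poisson equations with a prescribed harmonic part. Define linear operators on formal power series by
\begin{equation}\label{ops}
\Delta^{-1}(\rho^{2j}Y)=\frac{\rho^{2j+2}\,Y}{(2j+2)(2j+2\ell+3)},\qquad Q(\rho^{2j+2}Y)=\rho^{2j}Y,\qquad QY=0\qquad(Y\in\cH_\ell).
\end{equation}
Then $\Delta^{-1}u$ is the unique solution of $\Delta w=u$ with zero harmonic part, and $Qu=\rho^{-2}u$ whenever $u$ is divisible by $\rho^2$.

Prescribing the harmonic part means prescribing data on the complex null cone, which is also the setting of \cite{Fr,Ac}. Linear problems of this kind were treated by means of (\ref{dec}) by Ebenfelt and Render \cite{ER}. The difficulty is visible in (\ref{ops}). For bounded $j$ the operator $\Delta^{-1}$ gains only one power of the degree, while the perturbation in (\ref{feq}) is of second order. We recover the missing power by rewarding each factor $\rho^2$.

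Let $e_j(t)=\sum_{i=0}^jt^i/i!$. For $0<\lambda\le1$ and $\sigma=0,1,2$ we define
\begin{equation}\label{norm}
\|u\|_\sigma=\sum_{j,\ell}\frac{(1+n)^\sigma}{e_j(\lambda n)}\,|u_{j\ell}|,\qquad n=2j+\ell .
\end{equation}
The series of finite norm form a Banach space. We have $\|1\|_\sigma=\|y^i\|_0=1$ and $\|\rho^2\|_0\le1$. The norm of a harmonic series does not depend on $\lambda$.

\paragraph{Lemma 2:} With an absolute constant $C$, independent of $\lambda$, the following hold.
\begin{enumerate}
\item[(a)] $\|uu'\|_\sigma\le\|u\|_\sigma\|u'\|_\sigma$.
\item[(b)] $\|\partial_iu\|_\sigma+\|Xu\|_\sigma+\|Qu\|_\sigma\le C\|u\|_{\sigma+1}$ for $\sigma=0,1$.
\item[(c)] $\|\Delta^{-1}u\|_2\le\lambda^{-1}\|u\|_0$.
\item[(d)] If $u$ has no terms of degree $0$ or $1$, then $\|X^{-1}u\|_{\sigma+1}$ and $\|(X-1)^{-1}u\|_{\sigma+1}$ are at most $3\|u\|_\sigma$, for $\sigma=0,1$.
\item[(e)] $\sum_ne^{-\lambda n}\sup_{S^2}|u_{[n]}|\le\|u\|_0$. If this norm is finite, $\sum_nu_{[n]}$ converges to an analytic function in $\rho<e^{-\lambda}$.
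\item[(f)] If $u$ is analytic near $0$, then $\|u(\delta\,\cdot)\|_\sigma\le\sum_n(1+n)^{\sigma+1}\delta^n\sup_{S^2}|u_{[n]}|$, which is finite for small $\delta$.
\end{enumerate}

\paragraph{Proof:} We need three facts about (\ref{Ynorm}). For $Y\in\cH_\ell$ and $Y'\in\cH_{\ell'}$,
\begin{gather}
\sup_{S^2}|Y|\le|Y|,\qquad |\partial_iY|\le\sqrt2\,\ell\,|Y|,\label{Y1}\\
YY'=\sum_{i\ge0}\rho^{2i}Y_i\quad\mbox{with}\quad Y_i\in\cH_{\ell+\ell'-2i},\quad\sum_i|Y_i|\le|Y|\,|Y'| .\label{Y2}
\end{gather}
For $\nu\in S^2$ the zonal harmonic $Z^\ell_\nu$ with $Z^\ell_\nu(\nu)=1$ is a unit vector in $\cH_\ell$, and $Y(\nu)=(Y,Z^\ell_\nu)$. This gives the first inequality. The second follows from $\int_{S^2}\partial_iY\partial_iY=\ell(2\ell+1)\int_{S^2}Y^2$.

Inequality (\ref{Y2}) is the algebra property of the Fourier algebra of $SO(3)$ \cite{Ey}, and we recall the proof. Decompose $\cH_\ell\otimes\cH_{\ell'}=\bigoplus_L\cH_L$ isometrically and equivariantly, with projections $\Pi_L$. The vector $\Pi_L(Z^\ell_\nu\otimes Z^{\ell'}_\nu)$ is invariant under rotations about $\nu$. It therefore equals $c_LZ^L_\nu$, where $c_L$ is independent of $\nu$ and $\sum c_L^2=1$. Thus $YY'=\sum_Lc_L\Pi_L(Y\otimes Y')$ on $S^2$, and (\ref{Y2}) follows from the Cauchy--Schwarz inequality.

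The function $e_j(t)$ is non-decreasing in $j$ and in $t\ge0$, and $1\le e_j(t)\le e^t$. Comparison of coefficients shows that
\begin{gather}
e_j(t)\,e_{j'}(t')\le e_{j+j'}(t+t'),\qquad e_j(t+t')\le e^{t'}e_j(t),\label{e1}\\
\frac{t}{j+1}\,e_j(t)\le e_{j+1}(t)\le\Big(1+\frac t{j+1}\Big)e_j(t).\label{e2}
\end{gather}
Since (\ref{norm}) is a weighted $\ell^1$-norm, it suffices to prove (a)--(d) for single terms $u=\rho^{2j}Y$ of degree $n$ and $u'=\rho^{2j'}Y'$ of degree $n'$.

(a) Each term of $uu'$ has degree $n+n'$ and at least $j+j'$ factors $\rho^2$. Now use (\ref{Y2}), (\ref{e1}) and $1+n+n'\le(1+n)(1+n')$.

(b) We have $Xu=nu$ and $\partial_iu=\rho^{2j}\partial_iY+2j\rho^{2j-2}y_iY$. By (\ref{Y1})--(\ref{e2}), the two terms of $\partial_iu$ have norms at most $\sqrt2\,\ell e^\lambda\|u\|_\sigma$ and $2(j+\lambda n)e^\lambda\|u\|_\sigma$. For $j\ge1$ we get in the same way $\|Qu\|_\sigma\le(1+\lambda n/j)e^{2\lambda}\|u\|_\sigma$. All these factors are bounded by a constant times $1+n$.

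(c) By (\ref{e2}), $e_{j+1}(\lambda(n+2))\ge\lambda(n+2)\,e_j(\lambda n)/(j+1)$. Also $2j+2\ell+3\ge n+3$. Hence
\[
\frac{\|\Delta^{-1}u\|_2}{\|u\|_0}\le\frac{(n+3)^2}{2(j+1)(n+3)}\cdot\frac{j+1}{\lambda(n+2)}\le\frac1\lambda .
\]

(d) For $n\ge2$ we have $(1+n)/(n-1)\le3$.

(e) The inequality follows from (\ref{Y1}) and $e_j(\lambda n)\le e^{\lambda n}$. A real homogeneous polynomial $p$ of degree $n$ satisfies Kellogg's inequality $\sup_{S^2}|\nabla p|\le n\sup_{S^2}|p|$ \cite{Ke}. Iterating it in Taylor's formula gives $|p(a+ib)|\le(|a|+|b|)^n\sup_{S^2}|p|$ for $a,b\in{\bf R}^3$. So the series converges uniformly in the complex domain $|a|+|b|<e^{-\lambda}$.

(f) Orthogonality on $S^2$, the Cauchy--Schwarz inequality and $\sum_{\ell\le n}(2\ell+1)=(n+1)^2$ give
\begin{equation}\label{proj}
\sum_{2j+\ell=n}|u_{j\ell}|\le(n+1)\sup_{S^2}|u_{[n]}| ,
\end{equation}
from which the claim follows.\eop

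\subsection{Convergence of the Multipole Expansion}

An analytic solution in radial gauge has the physical components
\begin{equation}\label{series}
\phi=\sum_{n\ge0}\frac{f_{[n]}(x)}{r^{2n+1}},\qquad h_{ij}=\delta_{ij}+\sum_{n\ge2}\frac{k_{ij[n]}(x)}{r^{2n}} .
\end{equation}
Let $R_*$ be the infimum of the radii $r$ at which both series converge absolutely and uniformly in the angles. For $R>0$ we measure the strength of the moments by
\begin{equation}
\ve(R)=\sum_{\ell\ge0}(1+\ell)^2\,\frac{|H_\ell|}{R^{\ell+1}} .
\end{equation}
If $H$ is admissible, $\ve(R)$ is finite for $R>R_N$ and tends to zero as $R\to\infty$.

\paragraph{Theorem 1:} For every admissible $H$ there is exactly one germ of a solution, denoted by $\cS(H)$, which is analytic at $\Lambda$ in radial gauge and has the moments $H$. The coefficients $k_{[n]}$ and $f_{[n]}-H_n$ depend only on $H_0,\ldots,H_{n-2}$.

There are constants $\ve_0,C_0>0$, depending only on $q$, such that $\ve(R)\le\ve_0$ implies that (\ref{series}) converges to a solution in $r>R\,e^{C_0\ve(R)^2}$. In particular
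\begin{equation}\label{radius}
R_N\le R_*\le R\,e^{C_0\ve(R)^2}.
\end{equation}

\paragraph{Proof:} We identify $H$ with the series $\sum H_\ell$ and put
\[
\cG^A=-(\wt D^2-\Delta)f^A-(Q\tau)f^A-\rho^{-1}\Gamma^A_{BC}(\rho f)\big(f^Bf^C+2f^BXf^C+\rho^2\wt h^{ij}\partial_if^B\partial_jf^C\big).
\]
By Lemma~1, an analytic pair $(k,f)$ satisfying (\ref{gauge}) is a solution with moments $H$ if and only if
\begin{equation}\label{fix}
k=X^{-1}(X-1)^{-1}\cF(k,f),\qquad f=H+\Delta^{-1}\cG(k,f).
\end{equation}
Note that $\cF_{ij}$ is symmetric and that $\cF_{ij}y^j=0$ whenever $k_{ij}y^j=0$, because $(Xk_{ij})y^j=0$ and $v_jy^j=0$. So the right-hand side of the first equation is well defined and again satisfies the gauge condition.

Since $k$ starts at degree $2$, the coefficient $\cF_{[n]}$ involves only $k_{[m]}$ and $f_{[m]}$ with $m\le n-2$. Likewise $\cG_{[n-2]}$ involves only $k_{[m]}$ with $m\le n$ and $f_{[m]}$ with $m\le n-2$. Thus (\ref{fix}) determines first $k_{[n]}$ and then $f_{[n]}$ recursively. This proves uniqueness and the statement about the coefficients.

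We turn to convergence. The substitution $k(y)\to k(y/R)$, $f(y)\to R^{-1}f(y/R)$ maps solutions to solutions and replaces $H_\ell$ by $R^{-\ell-1}H_\ell$. We may therefore take $R=1$, so that $\ve:=\ve(1)=\|H\|_2$. For $\ve=0$ the solution is flat, so let $\ve>0$.

By Lemma~2(a), the power series for $\wt h^{ij}$ converges in $\|\cdot\|_2$, and those for $q_{AB}(\rho f)$ and $\rho^{-1}\Gamma^A_{BC}(\rho f)$ converge in $\|\cdot\|_0$, provided that $\|k\|_2,\|f\|_2\le c_0$ with a small $c_0=c_0(q)$. By Lemma~2(b), the first two derivatives of $k$ and $f$, and also $Q\tau$, are then bounded in $\|\cdot\|_0$ by a constant times $\|k\|_2$ or $\|f\|_2$.

Each term of $\cF$ is either independent of $f$ and at least quadratic in $k$, or at least quadratic in $f$. Each term of $\cG$ is either linear in $f$ and contains $k$, or at least cubic in $f$. Let $a,b\le c_0$, and consider two pairs in the set
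\[
B=\{(k,f):\ k_{ij}=k_{ji},\ k_{ij}y^j=0,\ \|k\|_2\le a,\ \|f\|_2\le b\}.
\]
Denoting differences by $\delta$, we obtain
\begin{align}
\|\delta\cF\|_0&\le C_1\big[(a+b^2)\,\|\delta k\|_2+b\,\|\delta f\|_2\big],\\
\|\delta\cG\|_0&\le C_1\big[b\,\|\delta k\|_2+(a+b^2)\,\|\delta f\|_2\big],
\end{align}
where $C_1$ depends on $q$ but not on $\lambda$.

Give $B$ the norm $\max(\|k\|_2/a,\|f\|_2/b)$. By Lemma~2(c,d), the map defined by the right-hand sides of (\ref{fix}) has Lipschitz constant at most
\begin{equation}\label{lip}
\max\Big\{9C_1\Big(a+b^2+\frac{b^2}a\Big),\ \frac{C_1(2a+b^2)}{\lambda}\Big\}.
\end{equation}
Now choose
\[
b=2\ve,\qquad a=36C_1b^2,\qquad\lambda=2C_1(2a+b^2)=:C_0\ve^2 .
\]
Take $\ve_0$ so small that $\ve\le\ve_0$ implies $a,b\le c_0$, $\lambda\le1$ and $9C_1(a+b^2)\le\frac14$. Then (\ref{lip}) is at most $\frac12$. The origin is mapped to $(0,H)$, which has norm $\frac12$. So the map is a contraction of $B$ into itself, and (\ref{fix}) has a solution in $B$.

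By Lemma~2(e), $k$ and $f$ are analytic in $\rho<e^{-\lambda}$. There $\wt h$ is positive definite and $\rho f$ lies in the domain of $q$, if $c_0$ was chosen small enough. Lemma~1 shows that we have a solution with moments $H$. Undoing the scaling gives the upper bound in (\ref{radius}). The lower bound follows from (\ref{proj}), since $H_n=f_{0n}$.\eop

\paragraph{Remark:} Multiply all moments by a factor $\nu$, which plays the role of the gravitational constant. Applying (\ref{radius}) with any fixed $R>R_N$, we find
\begin{equation}
\lim_{\nu\to0}R_*(\nu H)=R_N(H).
\end{equation}
So the estimate is sharp for weak fields. In general $R_*$ is larger than $R_N$. The Schwarzschild solution has $k_{ij}=-M^2(\rho^2\delta_{ij}-y_iy_j)$ and $f=(-M/(1-M^2\rho^2),0)$, whence $R_N=0$ and $R_*=|M|$.

\section{General Far Fields}
\subsection{Approximation to All Orders}

It remains to show that there are no far fields other than the $\cS(H)$. The first step is an asymptotic expansion. In vacuum it is due to Simon and Beig \cite{SiBe}; for weak fall-off see Kennefick and \'O Murchadha \cite{KO}. We follow the induction of \cite{SiBe}. It becomes shorter, and works for every $q$, because Theorem~1 supplies exact solutions to compare with.

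In this section $\partial_i$ and $\Delta$ refer to the physical coordinates $x^i$. We write $u=O^\infty(r^{-\beta})$ if all derivatives of $u$ of order $m$ are $O(r^{-\beta-m})$, for every $m\ge0$. Two elementary facts are needed. In both, $0<b<c$ are not integers.
\begin{enumerate}
\item[(A)] If $u=O^\infty(r^{-b})$ and $\Delta u=O^\infty(r^{-c-2})$, then
\[
u=\sum_{b<\ell+1<c}Y_\ell(x)\,r^{-2\ell-1}+O^\infty(r^{-c}),\qquad Y_\ell\in\cH_\ell .
\]
\item[(B)] If a 1-form satisfies $a=O^\infty(r^{-b})$ and $da=O^\infty(r^{-c-1})$, then $a=du+O^\infty(r^{-c})$ with $u=O^\infty(r^{1-b})$.
\end{enumerate}
Statement (A) is standard potential theory. For (B), extend $a$ smoothly to ${\bf R}^3$ and put
\begin{equation}\label{homot}
a'_j(x)=\int_{t_0}^1t\,x^i\,(\partial_ia_j-\partial_ja_i)(tx)\,dt ,
\end{equation}
with $t_0=0$ if $c<1$ and $t_0=\infty$ if $c>1$. Then $a'=O^\infty(r^{-c})$ and $da'=da$. As $N$ is simply connected, $a-a'=du$. The bound on $u$ follows by integration, after subtracting a constant if $b>1$.

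\paragraph{Lemma 3:} Every asymptotically flat solution has a $C^m$ compactification for each finite $m$.

\paragraph{Proof:} Decreasing $\alpha$ in (\ref{af}), we may take it irrational and less than $1$. Pass to harmonic coordinates near infinity \cite{Bar}. In these, (\ref{ric}) and (\ref{harm}) form a quasilinear elliptic system. Schauder estimates on dyadic annuli then show that (\ref{af}) holds with $O^\infty$ in place of $O$.

We claim that for each $\beta=\alpha,2\alpha,3\alpha,\ldots$ there are a chart and a finite sequence $H$ such that
\begin{equation}\label{ind}
\kappa_{ij}:=h_{ij}-h^H_{ij}=O^\infty(r^{-\beta}),\qquad\chi:=\phi-\phi^H=O^\infty(r^{-\beta}),
\end{equation}
where $(h^H,\phi^H)$ is $\cS(H)$ in the form (\ref{series}). For $\beta=\alpha$ take $H=0$.

Assume (\ref{ind}) and put $\beta'=\beta+\alpha$. Both solutions differ from the flat one by $O^\infty(r^{-\alpha})$. Subtracting their field equations, we find that $\Delta\chi$ and the linearized Ricci tensor of $\kappa_{ij}$ are $O^\infty(r^{-\beta'-2})$. In three dimensions the same then holds for the linearized Riemann tensor.

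By (A), $\chi=Y_\ell(x)r^{-2\ell-1}+O^\infty(r^{-\beta'})$, where the first term is present only if there is an $\ell$ with $\beta<\ell+1<\beta'$. In that case add $Y_\ell$ to $H_\ell$. By Theorem~1 this changes $\phi^H$ by $Y_\ell(x)r^{-2\ell-1}+O^\infty(r^{-\ell-2})$ and $h^H$ by $O^\infty(r^{-\ell-2})$. Since $\ell+2>\beta'$, we have achieved $\chi=O^\infty(r^{-\beta'})$ without affecting what we know about $\kappa_{ij}$.

Next let $F_{ijl}=\partial_i\kappa_{jl}-\partial_j\kappa_{il}$. Its curl with respect to the index $l$ is, up to a factor, the linearized Riemann tensor. By (B), $F_{ijl}=\partial_lA_{ij}+O^\infty(r^{-\beta'-1})$ with an antisymmetric $A_{ij}=O^\infty(r^{-\beta})$. The cyclic sum of $F_{ijl}$ vanishes, so
\[
\partial_i(\kappa_{jl}+A_{jl})-\partial_j(\kappa_{il}+A_{il})=O^\infty(r^{-\beta'-1}).
\]
Applying (B) once more and symmetrizing, we get
\[
\kappa_{ij}=\partial_ig_j+\partial_jg_i+O^\infty(r^{-\beta'}),\qquad g_i=O^\infty(r^{1-\beta}).
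\]
Pull $(h,\phi)$ back by $x\mapsto x-g(x)$, which is a diffeomorphism near infinity. This subtracts $\partial_ig_j+\partial_jg_i$ from $h_{ij}$, and all other changes of $h_{ij}$ and $\phi$ are $O^\infty(r^{-\beta'})$. The claim follows.

Finally take $\beta>m+1$, $y=x/r^2$ and $\Omega=\rho^2$. Then $\wt h_{ij}$ and $f$ differ from the analytic fields of $\cS(H)$ by terms which are $O(\rho^{\beta-1})$ and lose one power of $\rho$ with each $y$-derivative. Hence they are $C^m$.\eop

\subsection{Analyticity at Infinity for Arbitrary Mass}

As in \cite{BeSi,Ku}, we look for an elliptic system which is regular at $\Lambda$. In those papers $\Omega$ is constructed from the potentials, and this is where the mass has to be non-zero. We keep $\Omega$ as an unknown instead, together with an auxiliary scalar $s$, a device taken from Friedrich's conformal field equations \cite{Fr81}. The point to be checked is that the Cotton tensor stays regular.

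\paragraph{Theorem 2:} A solution with a $C^6$ compactification is equivalent to $\cS(H)$ for some admissible $H$. If the compactification is smooth, $H$ can be taken to be its sequence of moments.

\paragraph{Proof:} (1) \emph{Choice of gauge.} Near $\Lambda$ there is a solution $u$ of $(\wt D^2-\frac18\wt\R)u=0$ with $u=1$ and $du=0$ at $\Lambda$. Indeed, on a small ball rescaled to unit size, the solutions with boundary values $1,y^1,y^2,y^3$ are $C^1$-close to these functions, so a linear combination has the required 1-jet. Replace $\Omega$ by $u^2\Omega$, which makes $\wt\R=0$, and introduce harmonic coordinates for the new $\wt h_{ij}$. The fields $\wt h_{ij},\Omega,f$ are now $C^{5,\theta}$ for $0<\theta<1$. If they were smooth, they are still smooth and the moments are unchanged.

(2) \emph{Regular equations.} Indices are now moved with $\wt h_{ij}$. On $N$ define
\begin{gather*}
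\Omega_i=\wt D_i\Omega,\qquad p_i=\wt D_if,\qquad S_{ij}=\wt\R_{ij},\qquad s=\frac{\Omega_i\Omega^i}{2\Omega},\qquad\psi_i=\Omega p_i+\tfrac12f\Omega_i,\\
W^{BC}=\Omega\,p^B_i\,p^{Ci}+f^{(B}p^{C)}_i\Omega^i+\tfrac12s\,f^Bf^C,\qquad w=q_{BC}W^{BC}.
\end{gather*}
Then
\[
D_i\phi=\Omega^{-1/2}\psi_i,\qquad\psi^B_i\psi^{Ci}=\Omega W^{BC},\qquad\psi_i\Omega^i=\Omega\,(p_i\Omega^i+sf).
\]
By (\ref{even}), the quantities $q_{AB}$, $\Omega^{-1/2}\partial_Cq_{AB}$ and $\Omega^{-1/2}\Gamma^A_{BC}$, evaluated at $\phi=\Omega^{1/2}f$, are analytic functions of $(\Omega,f)$ near $(0,f(\Lambda))$.

Equ.~(\ref{ric}) gives $\R=\Omega^2w$ and, for the Schouten tensor $L_{ij}=\R_{ij}-\frac14\R h_{ij}$,
\begin{equation}\label{L}
\Omega L_{ij}=\langle\psi_i,\psi_j\rangle-\tfrac14\Omega w\,\wt h_{ij}.
\end{equation}
The conformal transformation law of the Schouten tensor is $\Omega L_{ij}=\Omega S_{ij}+\wt D_i\Omega_j-s\wt h_{ij}$. Therefore
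\begin{equation}\label{c1}
\wt D_i\Omega_j=\big(s-\tfrac14\Omega w\big)\wt h_{ij}-\Omega S_{ij}+\langle\psi_i,\psi_j\rangle .
\end{equation}
Differentiating the definition of $s$ and using (\ref{c1}), we obtain
\begin{equation}\label{c2}
\wt D_is=-S_{ij}\Omega^j+\langle\psi_i,\,p_j\Omega^j+sf\rangle-\tfrac14w\,\Omega_i .
\end{equation}
The conformal covariance of $D^2-\frac18\R$ turns (\ref{harm}) into
\begin{equation}\label{c3}
\wt D^2f^A=-\tfrac18wf^A-\Omega^{-1/2}\Gamma^A_{BC}W^{BC}.
\end{equation}
The trace of (\ref{c1}) is $\wt D^2\Omega=3s+\frac14\Omega w$. This is linear in $s$ with coefficient $3+\frac18\Omega\langle f,f\rangle$. So $s$ extends to $\Lambda$ as a $C^{3,\theta}$ function, and $s(\Lambda)=2$ by (\ref{Om}).

The Cotton tensor is conformally invariant: $\wt D_{[l}S_{i]j}=D_{[l}L_{i]j}$. It is also trace-free, so it suffices to compute it modulo terms of the form $\wt h_{j[l}a_{i]}$. We denote equality modulo such terms by $\equiv$. The relation between the two connections and (\ref{L}) give
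\begin{equation}\label{cot}
D_{[l}L_{i]j}\equiv\wt D_{[l}L_{i]j}+\Omega^{-1}\Omega_{[l}L_{i]j}\equiv\Omega^{-1}\wt D_{[l}\langle\psi_{i]},\psi_j\rangle .
\end{equation}
We have $\wt D_{[l}\psi_{i]}=\frac12\Omega_{[l}p_{i]}$. Moreover, by (\ref{c1}), $\wt D_l\psi_j$ differs by a multiple of $\wt h_{lj}$ from
\[
\Psi_{lj}=\Omega\wt D_lp_j+\Omega_lp_j+\tfrac12p_l\Omega_j+\tfrac12f\big(\langle\psi_l,\psi_j\rangle-\Omega S_{lj}\big).
\]
Hence the right-hand side of (\ref{cot}) is $\equiv\Omega^{-1}Z_{lij}$, where
\begin{equation}
Z_{lij}=\Omega^{-1/2}(\partial_Cq_{AB})\,\psi^C_{[l}\psi^A_{i]}\psi^B_j+\tfrac12\langle\Omega_{[l}p_{i]},\psi_j\rangle+\langle\psi_{[i},\Psi_{l]j}\rangle .
\end{equation}
Regard $Z_{lij}$ as an analytic function of the independent variables $\Omega,\Omega_i,f,p_i,\wt D_ip_j,S_{ij}$, and set $\Omega=0$. Then $\psi_i=\frac12f\Omega_i$, and every term containing $\Omega_{[l}\Omega_{i]}$ vanishes. What is left is
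\[
\tfrac14\Omega_j\,\Omega_{[l}\langle p_{i]},f\rangle+\tfrac14\Omega_j\,\Omega_{[i}\langle f,p_{l]}\rangle=0 .
\]
So $Z_{lij}$ is $\Omega$ times an analytic function. Taking trace-free parts, we arrive at
\begin{equation}\label{c4}
\wt D_{[l}S_{i]j}=B_{lij}(\wt h,\Omega,\wt D\Omega,f,p,\wt Dp,S)
\end{equation}
with $B_{lij}$ analytic in its arguments. Nowhere have we divided by $f$.

(3) \emph{Ellipticity.} Order the unknowns as $\wt h_{ij},\Omega,f,s,p_i,S_{ij}$. They satisfy, respectively,
\begin{itemize}
\item $\wt\R_{ij}[\wt h]=S_{ij}$, written in harmonic coordinates;
\item the trace of (\ref{c1});
\item Equ.~(\ref{c3});
\item the divergence of (\ref{c2});
\item $\wt D^2p_i=\wt D_i(\wt D^2f)+S_{ij}p^j$, with (\ref{c3}) inserted;
\item $\wt D^2S_{ij}=2\wt D^lB_{lij}+3S_{il}S^l{}_j-\wt h_{ij}S_{lm}S^{lm}$, which follows from (\ref{c4}), $\wt D^iS_{ij}=0$ and the Ricci identity.
\end{itemize}
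This is a system of second order, analytic in all its arguments. All unknowns are at least $C^{2,\theta}$, so it holds at $\Lambda$ by continuity. Each equation contains second derivatives of its own unknown only through a constant multiple of $\wt h^{lm}\partial_l\partial_m$, and other second derivatives only of unknowns earlier in the list. The principal symbol is thus triangular and invertible. By Morrey's theorem \cite{Mo}, $C^{2,\theta}$ solutions of an analytic elliptic system of second order are analytic. Hence $\wt h_{ij}$, $\Omega$, $f$ and $s$ are analytic near $\Lambda$.

(4) \emph{Passage to radial gauge.} Replacing $\Omega$ by $e^u\Omega$ changes $s$ to $e^{-u}(s+\Omega^i\partial_iu+\frac12\Omega\wt h^{ij}\partial_iu\,\partial_ju)$. We want this to equal $2$. Take analytic coordinates $y^i$ centred at $\Lambda$ with $\wt h_{ij}(0)=\delta_{ij}$. By (\ref{Om}), $\Omega^i=2y^i+b^i$ with $b^i=O(\rho^2)$. By (\ref{c2}), $s=2+O(\rho^2)$. The equation to be solved is
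\begin{equation}\label{HJ}
2(X-1)u=2-s-b^i\partial_iu-\tfrac12\Omega\wt h^{ij}\partial_iu\,\partial_ju+2(e^u-1-u).
\end{equation}
If $u$ has no terms of degree $0$ or $1$, neither has the right-hand side.

Substitute $y\to\delta y$ and use the norms (\ref{norm}) with $\lambda=1$. By Lemma~2(f), the coefficients $2-s$, $b^i$ and $\Omega\wt h^{ij}$ are replaced by series whose $\|\cdot\|_0$-norms are $O(\delta^2)$, $O(\delta)$ and $O(1)$. On the ball $\|u\|_1\le\delta$, the right-hand side of (\ref{HJ}) is therefore $O(\delta^2)$ in $\|\cdot\|_0$ and has Lipschitz constant $O(\delta)$. For small $\delta$, Lemma~2(d) and the contraction principle give an analytic solution with $u=0$ and $du=0$ at $\Lambda$. This second rescaling does not change the moments either.

In the new gauge $\Omega_i\Omega^i=4\Omega$, so $\Omega^{1/2}$ has a gradient of unit length. Its gradient lines are unit-speed geodesics. Followed backwards, they end at the strict minimum $\Lambda$. Hence $\Omega^{1/2}$ is the distance from $\Lambda$ in a small ball. Normal coordinates adapted to the chosen frame are analytic, and in them (\ref{gauge}) holds by the Gauss lemma.

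We now have an analytic solution in radial gauge. By Lemma~1(b) its moments are the harmonic part of a convergent series, so they are admissible by (\ref{proj}). By Theorem~1 the solution is $\cS(H)$.\eop

\subsection{Classification of Far Fields}

Lemma~3 and Theorems~1 and 2 together give our main result.

\paragraph{Main Theorem:} Consider the field equations (\ref{ric}), (\ref{harm}) with an analytic target metric satisfying (\ref{even}), in particular the stationary vacuum or Einstein--Maxwell equations. No condition is imposed on the monopoles.
\begin{enumerate}
\item[(a)] Every asymptotically flat solution has an analytic compactification. In a suitable chart it is given near infinity by the convergent series (\ref{series}).
\item[(b)] A sequence $H=(H_\ell)$ is the sequence of moments of a smoothly compactified solution if and only if
\[
\limsup_{\ell\to\infty}|H_\ell|^{1/\ell}<\infty .
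\]
The radius of convergence then obeys (\ref{radius}).
\item[(c)] Two solutions with the same moments are equivalent.
\end{enumerate}

Finally we return to spacetime. In the vacuum case write $H_\ell=(H^M_\ell,H^S_\ell)$. With the signs of (\ref{hansen}), the mass is $-H_0^M$.

\paragraph{Corollary:} Two sequences $H^M,H^S$ are the mass and angular momentum moments of an asymptotically flat stationary vacuum spacetime (\ref{g}) if and only if they are admissible and $H^S_0=0$. Near spatial infinity the spacetime is unique up to isometry.

\paragraph{Proof:} The potentials $\phi_M,\phi_S$ determine $V$ and $\omega$ through (\ref{hansen}), so only $\varphi_i$ remains to be found from (\ref{twist}). The 2-form $V^{-2}*d\omega$ is closed by (\ref{harm}). Since $\omega=2H^S_0/r+O^\infty(r^{-2})$, its flux through large spheres is a non-zero multiple of $H^S_0$. Hence $H^S_0=0$ is necessary.

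If $H^S_0=0$, the 2-form is $O^\infty(r^{-3})$. Using it in place of $da$ in (\ref{homot}), with $t_0=\infty$, gives a solution $\varphi_i=O^\infty(r^{-2})$ of (\ref{twist}). Any other solution differs from this one by a gradient, which is absorbed by a change of $t$. The remaining assertions are parts (b) and (c) of the Main Theorem.\eop

In particular, any finite collection of mass and angular momentum moments with $H_0^S=0$, without any symmetry, belongs to an exact stationary vacuum far field all of whose other moments vanish.

\end{document}
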